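\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\DD{\mathbb D}
\def\cP{\mathcal P}
\def\cW{\mathcal W}
\def\hM{\widehat M}
\def\htop{h_{\rm top}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\inte{\operatorname{int}}
\numberwithin{equation}{section}

\begin{document}
\title{Entropy and horseshoes for analytic impulsive semiflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the variational principle for injective analytic impulsive semiflows in dimension three, and we show that their entropy is approximated by hyperbolic horseshoes. The impulsive set may have a boundary and may be grazed by the flow. No hyperbolicity, integrability or genericity is assumed. A measure of maximal entropy exists whenever the entropy exceeds an explicit rate of grazing. The variational principle and the approximation by horseshoes also hold for every piecewise analytic planar billiard map, and we obtain a measure of maximal entropy for the Bunimovich stadium.
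\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In an impulsive system a point follows a flow $\varphi$ until it meets a set $D$, jumps according to a map $I$, and then follows the flow again. With the aim of selecting meaningful invariant measures, Alves, Carvalho and V\'asquez \cite{ACV} defined a topological entropy for such systems and proved a variational principle. Their work has been extended to other entropies, to pressure and to equilibrium states \cite{ACS,JS,BR,ABS,TP}. These results need $D$ to behave like a cross-section without boundary. Gluing each $x\in D$ to $I(x)$ then produces a continuous semiflow, to which the classical theory applies.

If $D$ has a boundary, or is grazed by the flow, then arbitrarily close trajectories may hit it or miss it, and gluing does not restore continuity. The return map is discontinuous, and grazing makes its derivative unbounded. Billiard maps have the same features. Pesin theory for such maps \cite{KS,LM} is confined to \emph{adapted} measures, those which integrate the logarithm of the distance to the singularities. Measures of positive entropy need not be adapted \cite{CDLZ}. So this theory does not tell whether the topological entropy is seen by horseshoes, or by invariant measures at all. Both questions have been settled for piecewise affine surface homeomorphisms \cite{B09} and, using uniform hyperbolicity, for finite horizon Sinai billiards \cite{BD,CD}.

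Here we answer both questions for injective analytic systems in dimension three, by extending Katok's horseshoe theorem \cite{Ka} to all ergodic measures of positive entropy, adapted or not.

\subsection{Surface maps with singularities}
We use the standard properties of bounded subanalytic sets, for which we refer to \cite{BM}. Invariant measures are Borel probabilities, and the supremum of an empty set of entropies is $0$.

\begin{definition}\label{def.alg}
An injective map $f$ from a subset of $\R^2$ into $\R^2$ is \emph{algebroid} if:
\begin{enumerate}
\item its graph is bounded and subanalytic;
\item the closure $K$ of its graph lies in a complex analytic subset $\Gamma$ of an open set of $\C^2\times\C^2$, of pure dimension $2$, on which both projections to $\C^2$ have discrete fibres.
\end{enumerate}
\end{definition}

Thus $f$ and $f^{-1}$ may have discontinuities and singularities like $\sqrt x$. Let $M$ be the union of the domain and the image of $f$. For a finite subanalytic partition $\cP$ of $M$, let $N_n(\cP)$ be the number of $\cP$-itineraries of orbit segments of length $n$. We set
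$$\htop(f)=\sup_{\cP}\lim_{n\to\infty}\frac1n\log^+N_n(\cP).$$
This is at least the entropy defined by separated sets, and the next theorem shows that the two are equal. A \emph{horseshoe} of $f$ is an invariant Cantor set, near which $f$ is an analytic diffeomorphism, and which is transitive, hyperbolic and locally maximal.

\begin{maintheorem}\label{teo.A}
Let $f$ be an algebroid map.
\begin{enumerate}
\item $\htop(f)=\sup_\mu h_\mu(f)<\infty$, where $\mu$ runs over the invariant measures of $f$.
\item Let $\mu$ be ergodic with $h_\mu(f)>0$, and let $S\subset\R^2$ be compact and subanalytic with $\dim S\le1$. Then $\mu(S)=0$. For every $\epsilon>0$ and every weak$^*$ neighbourhood $\mathcal U$ of $\mu$, there is a horseshoe $\Lambda$ disjoint from $S$, with $\htop(f|_\Lambda)>h_\mu(f)-\epsilon$, all of whose invariant measures lie in $\mathcal U$.
\end{enumerate}
\end{maintheorem}

Injectivity and the dimension both matter, as examples going back to \cite{B97,KR} show. The map $(x,y)\mapsto(x/2,x/2-|y|)$ on $\{0<x\le1,\ |y|\le x\}$ has no invariant measure. Yet it has entropy at least $\log2$, since $y/x$ evolves by the tent map. Adding a coordinate $z\mapsto z/3\pm1/2$, according to the sign of $y$, gives an injective example in $\R^3$.

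\subsection{Impulsive semiflows}
Let $\varphi$ be the flow of a complete analytic vector field without zeros on an analytic Riemannian $3$-manifold $\mathcal N$. Let $\Sigma\subset\mathcal N$ be an analytic surface, $D\subset\Sigma$ a compact subanalytic set, and $I:\Sigma\to\mathcal N$ an analytic embedding with $I(D)\cap D=\emptyset$. The trajectory $\psi_t(x)$ of $x\notin D$ follows $\varphi$, jumps to $I(y)$ whenever it arrives at a point $y\in D$, and is continuous from the right. We write $\tau_n(x)$ for the time of the $n$th jump and $y_n(x)\in D$ for the point where it occurs.

\begin{definition}
Let $X\subset\mathcal N\setminus D$ be relatively compact and subanalytic, with $\psi_t(X)\subset X$ for $t\geq0$. We call $\psi$ an \emph{injective analytic impulsive semiflow} on $X$ if:
\begin{enumerate}
\item neither $\Sigma$ nor $I(\Sigma)$ contains an arc of a $\varphi$-orbit;
\item each $\psi_t$ is injective on $X$.
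\end{enumerate}
\end{definition}

Condition (1) allows tangencies of every finite order. Condition (2) says that trajectories do not merge.

We use the entropy of \cite{ACV}. Remove from $(0,T]$ the open $\delta$-neighbourhoods of the times $\tau_n(x)\le T$, and let $B^\tau(x,T,\epsilon,\delta)$ be the set of $x'\in X$ with $\dist(\psi_tx,\psi_tx')<\epsilon$ at all remaining times $t$. Let $s^\tau(T,\epsilon,\delta)$ be the supremum of the cardinalities of the finite subsets of $X$ in which no point belongs to the ball of another. Then
$$\htop^\tau(\psi)=\lim_{\delta\to0}\lim_{\epsilon\to0}\limsup_{T\to\infty}\frac1T\log s^\tau(T,\epsilon,\delta).$$
We denote by $\mathcal M_\psi(X)$ the set of invariant measures of $\psi$. A \emph{horseshoe} of $\psi$ is the suspension of a horseshoe of a return map, whose trajectories arrive at $D$ only transversally and at interior points. Its entropy is the classical entropy of the suspension flow.

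\begin{maintheorem}\label{teo.B}
Every injective analytic impulsive semiflow satisfies
$$\htop^\tau(\psi)=\sup\{h_\mu(\psi_1):\mu\in\mathcal M_\psi(X)\}=\sup\{\htop(\psi|_\Lambda):\Lambda\text{ is a horseshoe}\}<\infty.$$
If $\htop^\tau(\psi)>0$, then the number $p(T)$ of hyperbolic periodic orbits of period at most $T$ satisfies $\liminf_{T\to\infty}\frac1T\log p(T)\ge\htop^\tau(\psi)$.
\end{maintheorem}

For $y\in D$, let $m(y)$ be the multiplicity with which the $\varphi$-orbit of $y$ meets $\Sigma$ at $y$. It is $1$ at a transverse point and $2$ at an ordinary grazing point. Let $m_r(y)$ be the maximum of $m$ over the points of $D$ within distance $r$ of $y$. The \emph{grazing rate} of $\psi$ is
$$\kappa(\psi)=\lim_{r\to0}\limsup_{T\to\infty}\ \sup_{x\in X}\frac1T\sum_{\tau_n(x)\le T}\log m_r(y_n(x)).$$

\begin{maintheorem}\label{teo.C}
If an injective analytic impulsive semiflow satisfies $\htop^\tau(\psi)>\kappa(\psi)$, then it has a measure of maximal entropy. In particular, this is so when $\htop^\tau(\psi)>0$ and $\varphi$ is transverse to $\Sigma$ along $D$.
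\end{maintheorem}

This hypothesis is the analogue of the sparse recurrence condition of Baladi and Demers \cite{BD}; see also \cite{Ca}. We do not decide whether it can be dropped, and we do not address uniqueness.

\subsection{Billiards}
A \emph{piecewise analytic table} is a compact planar domain bounded by finitely many regular arcs, analytic up to and including their endpoints, and meeting only at endpoints. Corners, cusps and inflections are allowed. The billiard map is left undefined at corners and at tangential collisions, and its entropy is defined by subanalytic partitions, as above.

\begin{maintheorem}\label{teo.D}
The billiard map of every piecewise analytic table satisfies the conclusions of Theorem~\ref{teo.A}. If each arc is either straight or focusing with nowhere vanishing curvature, then the billiard map has a measure of maximal entropy.
\end{maintheorem}

Lima and Matheus \cite{LM}, with Bunimovich billiards in mind, asked whether billiard maps have measures of maximal entropy. Theorem~\ref{teo.D} gives a positive answer for all tables bounded by segments and focusing circular arcs, such as the stadium.

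The proofs run as follows. Section~\ref{se.volume} gives a substitute for the theory of Yomdin and Newhouse \cite{Yo,Ne}, in which a passage near a singularity has a bounded cost, however close it is. The version of that theory for meromorphic maps in \cite{DV} needs an integrability condition. As in Gromov's work \cite{Gr}, we pass from volumes to orbit counts by Lelong's inequality. Section~\ref{se.curves} shows that a curve meets only about $e^{hn}$ of the $e^{2hn}$ typical dynamical balls over the time interval $[-n,n]$. In Section~\ref{se.horse} we use this to build stable and unstable arcs without Lyapunov exponents. The use of empirical distributions of reparametrized curves is inspired by \cite{Bur}. From these arcs we get topological horseshoes in the manner of \cite{KY}. They stay away from the singularities, so Katok's theorem applies to them. Section~\ref{se.return} treats semiflows, and the last section contains examples and the proof of Theorem~\ref{teo.D}.

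\section{The volume of dynamical balls}\label{se.volume}

We write $B(p,R)$ for an open ball in $\C^2$, $\DD(t,s)$ for an open disc in $\C$, and $\DD$ for the unit disc. The facts on analytic sets that we need are in \cite{De}. In particular, \emph{Lelong's inequality} says that an analytic subset of pure dimension $d$ of a ball of radius $b$ in $\C^n$, passing through the centre, has volume at least $\pi^db^{2d}/d!$, whatever $n$ is.

\subsection{A volume estimate}
Fix $0<R<1$. A \emph{step of degree $m$ from $p$ to $q$} is an analytic subset of $B(p,R)\times\C^2$ which is contained in $B(p,R)\times B(q,1)$ and has at most $m$ points over each point of $B(p,R)$.

\begin{lemma}\label{le.volume}
For small $r>0$ there are $C>0$ and $a=a(r)>1$, with $a(r)\to1$ as $r\to0$, such that the following holds. Let $d\in\{1,2\}$, and let $\sigma$ be a holomorphic map from the unit ball of $\C^d$ to $\C^2$ whose image has diameter at most $1/2$. For $0\le k<n$, let $W_k$ be a step of degree $m_k$ from $x_k$ to $x_{k+1}$. Then the $2d$-dimensional volume of
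$$Z=\big\{(t,z_0,\dots,z_n):|t|<\tfrac9{10},\ z_0=\sigma(t),\ (z_k,z_{k+1})\in W_k,\ |z_k-x_k|<r\big\}$$
is at most $C(n+2)^da^{dn}m_0\cdots m_{n-1}$.
\end{lemma}

\begin{proof}
We may assume $Z\neq\emptyset$, so that $|\sigma-x_0|\le1$. Put
$$\Theta=\log\frac{R^2}{2r^2}-1,\qquad a=\frac{\log(1/r^2)+3}{\Theta},\qquad w_k=\log\frac{r^2+|z_k-x_k|^2}{2r^2},$$
with $r$ so small that $\Theta>6$. Let $\chi(s,s')$ be a smooth convex function, nondecreasing in each variable, which lies between $\max(s,s')-1$ and $\max(s,s')$ and equals $\max(s,s')-1$ when $|s-s'|\ge2$. Define smooth plurisubharmonic functions of $(t,z_0,\dots,z_k)$ by
$$v_{-1}=\Theta\,\frac{|t|^2-0.81}{0.19},\qquad v_k=\chi(av_{k-1},w_k).$$
All of them are negative on $Z$.

Let $\Omega_{-1}$ be the unit ball of $\C^d$. Given $\Omega_{k-1}$, let $\Omega'_k$ be obtained by adjoining a coordinate $z_k$ with $(z_{k-1},z_k)\in W_{k-1}$, or with $z_0=\sigma(t)$ if $k=0$. Let $\Omega_k=\Omega_k'\cap\{v_k<\Theta\}$. On $\Omega_k$ we have $w_k<\Theta+1$, hence $|z_k-x_k|<R$. So each projection $\Omega'_k\to\Omega_{k-1}$ is proper and at most $m_{k-1}$-to-one, where $m_{-1}=1$.

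We claim that $\Omega_k\cap\{v_k\le c\}$ is compact for $c<\Theta$. This is clear for $k=-1$; assume it for $k-1$. On $\Omega'_k$ we have $w_k\le\log(1/r^2)=a\Theta-3$. Outside the compact subset $\{av_{k-1}\le a\Theta-1\}$ of $\Omega_k'$ we therefore have
$$v_k=av_{k-1}-1>\Theta.$$
This proves the claim. By Stokes' theorem on the $d$-dimensional part of $\Omega_k'$, it also gives the equality in
\begin{equation}\label{eq.stokes}
\int_{\Omega_k}(dd^cv_k)^d\le\int_{\Omega'_k}(dd^cv_k)^d=a^d\int_{\Omega'_k}(dd^cv_{k-1})^d\le a^dm_{k-1}\int_{\Omega_{k-1}}(dd^cv_{k-1})^d.
\end{equation}

Finally, the function $u=(|t|^2+\sum_k|z_k-x_k|^2)/(n+2)$ takes values in $[0,1]$ on $\Omega_n$. So $\chi(av_n,u+2)$ equals $u+1$ on $Z\subset\Omega_n$, and equals $av_n-1$ outside a compact subset of $\Omega_n$. As before,
$$\int_Z(dd^cu)^d\le a^d\int_{\Omega_n}(dd^cv_n)^d.$$
The left side is a constant times $(n+2)^{-d}\operatorname{vol}(Z)$, and \eqref{eq.stokes} bounds the right side.
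\end{proof}

\subsection{Limit orbits}
From now until Section~\ref{se.return}, $f$ is an algebroid map. A \emph{$\Gamma$-orbit} is a sequence in $\C^2$ with $(z_k,z_{k+1})\in\Gamma$ for all $k$. A \emph{limit orbit} is a sequence $x=(x_k)_{k\in\Z}$ each finite block of which is a limit of orbit segments of $f$. Limit orbits form a compact space $\hM$, on which the shift $\hat f$ is a homeomorphism. Every invariant measure of $f$ lifts to $\hM$ with the same entropy. We write $h(\nu)=h_\nu(\hat f)$, and we regard functions on $K$ as functions of $(x_0,x_1)$.

Let $m(p,q)$ be the local degree of the first projection of $\Gamma$ at $(p,q)$. It is upper semicontinuous. Each $(p,q)\in K$ has arbitrarily small neighbourhoods $U\times V$ such that $\Gamma\cap(U\times V)\to U$ is a branched covering of degree $m(p,q)$. Given a continuous function $g>\log m$ on $K$, a finite subcover and its Lebesgue number provide $R>0$ with the following property.
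\begin{itemize}
\item[(S)] For each $(p,q)\in K$ there is an open set $V\supset B(q,R)$ such that $\Gamma\cap(B(p,R)\times V)$ is a step from $p$ to $q$, and is a branched covering of $B(p,R)$ of degree at most $e^{g(p,q)}$.
\end{itemize}
With these steps, the set $Z$ of Lemma~\ref{le.volume} has pure dimension $d$, since each step has finite fibres and imposes a condition of codimension two.

\begin{lemma}\label{le.usc}
We have $\htop(\hat f)<\infty$. If ergodic measures $\nu_j$ on $\hM$ converge to $\nu$, then
$$\limsup_jh(\nu_j)\le h(\nu)+\int\log m\,d\nu.$$
\end{lemma}

\begin{proof}
Take $g$ and $R$ as in (S), a small $r$, and a finite partition $\mathcal R$ of $\hM$ on whose elements $x_0$ varies by less than $r/2$. Apply Lemma~\ref{le.volume} with $d=2$ and $\sigma(t)=x_0+t/4$. By Lelong's inequality, a $\delta$-separated set of blocks $(x'_0,\dots,x'_n)$ of limit orbits with the same $\mathcal R$-itinerary as $x$ has at most $C_\delta(n+2)^2a^{2n}\exp\sum_{k<n}g(\hat f^kx)$ elements. Katok's entropy formula \cite{Ka} then gives, for every ergodic $\nu'$,
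$$h(\nu')\le h(\nu',\mathcal R)+2\log a+\int g\,d\nu'.$$
This proves finiteness. Choose $\mathcal R$ with $\nu$-null boundary, so that $\limsup_jh(\nu_j,\mathcal R)\le h(\nu)$. Then let $r\to0$, and let $g$ decrease to $\log m$.
\end{proof}

\section{Curves are avoided}\label{se.curves}

\subsection{Atoms}
We first treat measures concentrated over countably many points. The count of sectors below is in the spirit of the bounds on multiplicity in \cite{B97,B09}.

\begin{lemma}\label{le.atoms}
If $\nu$ is ergodic on $\hM$ and $\nu\{x_0=p\}>0$ for some $p$, then $h(\nu)=0$.
\end{lemma}

\begin{proof}
A \emph{sector} based at $q$ is a nonempty connected germ at $q$ of a subanalytic subset of $\R^2\setminus\{q\}$. Suppose that $f$ is defined and continuous on a sector. Its cluster set along the sector is connected and lies in a finite fibre of $K$, so it is a point $q'$. As the fibres of $K$ in the other direction are also finite, $f$ maps the sector onto a sector based at $q'$.

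Take a compact subanalytic curve $S$ such that each component of $\R^2\setminus S$, and each half-branch of $S$, either misses the domain of $f$ or lies in it with $f$ continuous on it. Let $b$ bound the number of half-branches of $S$ at any point. A sector containing $c$ of these half-branches is cut by $S$ into at most $2c+1$ sectors. Start with the punctured neighbourhood of $p$. At each stage cut all sectors by $S$, discard those outside the domain, and apply $f$. By injectivity, the sectors present at a given stage are pairwise disjoint. A block $(x_0,\dots,x_n)$ of a limit orbit with $x_0=p$ is either an orbit segment of $p$ or the sequence of successive base points of a sector of stage $n$.

Almost every limit orbit passes through $p$, and $K$ has finite fibres. So the law of $x_0$ is purely atomic. Given $\beta>0$, take a finite set $A$ with $\nu\{x_0\in A\}>1-\beta$. Give a sector the weight $(2b+1)^{-j}$, where $j$ is the number of earlier stages at which its base point was outside $A$. Sectors based outside $A$ do not increase the total weight. Those based in $A$ are disjoint, so they increase it by at most $2b|A|$ at each stage. Hence at most $(1+2b|A|n)(2b+1)^{\beta n}$ sectors of stage $n$ have $j\le\beta n$. For large $n$ the corresponding blocks, together with the orbit segment of $p$, carry measure at least $\nu\{x_0=p\}/2$. Thus $h(\nu)\le\beta\log(2b+1)$, and $\beta$ is arbitrary.
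\end{proof}

\subsection{Measures of positive entropy}
By a \emph{curve} we now mean a compact subset of $\C^2$ covered by finitely many sets $\sigma(\{|t|\le1/2\})$, where $\sigma:\DD\to\C^2$ is holomorphic with image of diameter at most $1/2$. Let $\Gamma^1$ be the set of points near which $\Gamma$ is not the graph of a biholomorphism. It is analytic of dimension at most $1$, and $m=1$ outside it. By Puiseux's theorem, projections of compact subsets of $\Gamma^1$ are curves, and so are compact subanalytic subsets of $\R^2$ of dimension at most $1$.

\begin{proposition}\label{pr.avoid}
Let $\nu$ be ergodic on $\hM$ with $h(\nu)>0$.
\begin{enumerate}
\item $\nu$ is the lift of an $f$-invariant measure $\mu$ which vanishes on every curve. In particular, $m=1$ almost everywhere.
\item There is $r_0>0$ with the following property. For a curve $S$, let $\ell_S(x)$ be the least $n$ such that no $\Gamma$-orbit $(z_k)_{|k|\le n}$ with $|z_k-f^kx|\le r_0$ has $z_0\in S$. Then, for $\mu$-almost every $x$, we have $\ell_S(x)<\infty$, and $\ell_S(f^kx)\le|k|$ whenever $|k|$ is large.
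\end{enumerate}
\end{proposition}

\begin{proof}
Let $h=h(\nu)<\infty$ and $\epsilon=h/20$. By Lemma~\ref{le.atoms}, the law of $x_0$ has no atoms. We do not know yet that $\Gamma^1$ is negligible. So we put $\Gamma_k(x)=\Gamma^1$ if $(x_k,x_{k+1})\in\Gamma^1$, and $\Gamma_k(x)=\Gamma$ otherwise. Outside a countable set, $\Gamma^1$ is a smooth curve immersed by both projections. Hence, almost surely, both projections of $\Gamma_k(x)$ are injective near $(x_k,x_{k+1})$.

\smallskip\noindent\emph{Step 1: labels.}
For each $n$, triangulate a square containing $\overline M$ so that on each open simplex the map $(f^k)_{|k|\le n}$ is either nowhere defined or defined and continuous. A point which is not a vertex is adherent to at most three open simplices. Each of them gives at most one cluster value, since cluster sets are connected and finite. So, for $p$ outside a countable set, at most three limit orbits have $x_0=p$. Numbering them gives a Borel function $\omega:\hM\to\{1,2,3\}$ such that $x\mapsto(x_0,\omega(x))$ is injective on a set of full measure.

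\smallskip\noindent\emph{Step 2: constants.}
Let $m_*$ bound the cardinality of the fibres of both projections on a compact neighbourhood of $K$ in $\Gamma$. Choose $\beta>0$ so that, for large $n$, the number of subsets of $\{0,\dots,n\}$ with at most $\beta n$ elements, multiplied by $3(3m_*)^{\beta n}$, is at most $e^{\epsilon n}$.

By Lusin's theorem there is a compact set $Y$ with $\nu(Y)>1-\beta/3$, on which the two injectivity properties above hold and the data
\begin{equation}\label{eq.data}
\omega(x),\quad\omega(\hat fx),\quad\omega(\hat f^{-1}x),\quad\Gamma_0(x),\quad\Gamma_{-1}(x)
\end{equation}
are locally constant. By compactness there is $R>0$ such that, for every $x\in\hM$, the set $\Gamma_0(x)\cap(B(x_0,R)\times B(x_1,R))$ lies in a step from $x_0$ to $x_1$ of degree $m_*$, and of degree $1$ if $x\in Y$. We require the same of $\Gamma_{-1}(x)$, read backwards from $x_0$ to $x_{-1}$. Now take $r<R/4$ so small that:
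\begin{itemize}
\item[(a)] $\log a(2r)<\epsilon$;
\item[(b)] if $x,x'\in Y$ have the same label and $|x_0-x'_0|<2r$, then they have the same data \eqref{eq.data}, and $|x_{\pm1}-x'_{\pm1}|<R/2$;
\item[(c)] for almost every $x$ and large $n$, we have $\nu\{x':|x'_k-x_k|\le2r,\ 0\le k\le2n\}\le e^{-2(h-\epsilon)n}$, and likewise for $-2n\le k\le0$.
\end{itemize}
Item (b) is possible because a continuous injection of a compact set has a continuous inverse. Item (c) is the Brin--Katok theorem \cite{BK}.

Let $\mathcal R$ be a finite partition of $\hM$ on whose elements $1_Y$, $\Gamma_0$ and $\Gamma_{-1}$ are constant and $x_0$ varies by less than $r$. Consider the $\mathcal R$-words of length $n+1$ in which the blocks of a fixed large length have nearly their $\nu$-frequencies. There are at most $e^{(h+\epsilon)n}$ of them for large $n$; see \cite{Sh}. Call $x$ \emph{$n$-typical} if its words on $[-n,0]$ and $[0,n]$ are of this kind, if $\hat f^kx\notin Y$ for at most $\beta n$ indices $|k|\le n$, and if
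\begin{equation}\label{eq.ball}
\nu\{x':|x'_k-x_k|\le2r,\ |k|\le n\}\le e^{-2(h-\epsilon)n}.
\end{equation}
By (c) and the ergodic theorem, $\hat f^nx$ and $\hat f^{-n}x$ are almost surely $n$-typical for all large $n$.

\smallskip\noindent\emph{Step 3: the count.}
Fix a disc $\sigma$ as in the definition of a curve, and put
$$Z(x)=\big\{(t,z_{-n},\dots,z_n):|t|<\tfrac9{10},\ z_0=\sigma(t),\ (z_k,z_{k+1})\in\Gamma_k(x),\ |z_k-x_k|<r\big\}.$$
Let $\mathcal B_n$ be the set of $n$-typical $x$ for which $Z(x)$ has a nonisolated point with $|t|\le1/2$ and $|z_k-x_k|\le r/2$ for all $k$. We claim that, for large $n$, its outer measure satisfies
\begin{equation}\label{eq.bad}
\nu(\mathcal B_n)\le e^{-hn/2}.
\end{equation}
Let $E\subset\mathcal B_n$ be a maximal set any two points of which differ by more than $2r$ at some time $|k|\le n$. The sets $Z(x)$, $x\in E$, are disjoint. By Lelong's inequality their union $Z_E$ has area at least $|E|\pi r^2/4$. This area is at most the sum of the areas, with multiplicity, of the projections of $Z_E$ to the forward coordinates $(t,z_0,\dots,z_n)$ and to the backward coordinates $(t,z_0,\dots,z_{-n})$.

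The forward projection is at most $e^{\epsilon n}$-to-one. Indeed, fix $z_0$. Specify $\omega(x)$, the set of $k\in[-n,0]$ with $\hat f^kx\notin Y$, and, for each such $k>-n$, the point $z_{k-1}$ and the label $\omega(\hat f^{k-1}x)$. At every other $k$, these two are determined by $z_k$ and $\omega(\hat f^kx)$, because of (b) and because the step has degree $1$. The choice of $\beta$ gives the bound.

The image of the forward projection is covered by sets as in Lemma~\ref{le.volume}, with $d=1$ and radius $2r$, one for each word on $[0,n]$ of an $n$-typical point. Each of them has area at most $C(n+2)e^{\epsilon n}m_*^{\beta n}\le e^{3\epsilon n}$. The backward projection is treated in the same way. Therefore $|E|\pi r^2/4\le2e^{(h+5\epsilon)n}$. As $\mathcal B_n$ is covered by $|E|$ sets of the form \eqref{eq.ball}, we get \eqref{eq.bad}.

\smallskip\noindent\emph{Step 4: conclusion.}
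There are finitely many patterns $(\Gamma_k(x))_{-n\le k<n}$, and the analytic set defined by each pattern has countably many isolated points. So almost every $n$-typical $x$ with $x_0\in\sigma(\{|t|\le1/2\})$ lies in $\mathcal B_n$. Letting $n\to\infty$, we see that $\nu\{x_0\in S\}=0$ for every curve $S$. Outside a curve, every point in the closure of the domain of $f$ is an interior point of it at which $f$ is continuous. Hence $x_{k+1}=f(x_k)$ almost surely, which proves (1).

It follows that $\Gamma_k(x)=\Gamma$ almost surely, and then $Z(x)$ has no isolated points. Item (2), with $r_0=r/2$, now follows from \eqref{eq.bad} and the Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{teo.A}(1)}\label{ss.vp}
Given a finite subanalytic partition $\cP$ of $M$, we may \emph{pull its elements apart}, translating them until their closures are disjoint. The resulting map is algebroid: between each pair of elements we use a translate of $\Gamma$. For the same reason, if condition (2) of Definition~\ref{def.alg} holds between each pair of elements separately, then it holds globally after pulling them apart.

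After this operation the $\cP$-itinerary is a continuous function on $\hM$. By compactness, for each $l$ there is $l'$ with the following property: in any itinerary, each subword of length $l$ at distance at least $l'$ from both ends is read by a limit orbit. So $N_n(\cP)$ grows at a rate at most $\htop(\hat f)$. More generally, sums over itineraries weighted by a potential constant on the elements of $\cP$ grow at a rate at most its pressure on $\hM$.

By the classical variational principle and Proposition~\ref{pr.avoid}, we have $\htop(\hat f)=\sup_\mu h_\mu(f)$, and this is finite by Lemma~\ref{le.usc}. Hence $\htop(f)\le\sup_\mu h_\mu(f)$. Conversely, $h_\mu(f,\cP)\le\htop(f)$, and $\cP$ may have arbitrarily small diameter. \qed

\medskip
The same ingredients give a criterion for the supremum to be attained.

\begin{proposition}\label{pr.mme}
Let $\rho>0$ be continuous on $K$, and suppose that $h_*=\sup_\mu h_\mu(f)/\int\rho\,d\mu$ is positive. If $\int\log m\,d\nu<h_*\int\rho\,d\nu$ for every ergodic $\nu$ on $\hM$, then the supremum is attained.
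\end{proposition}

\begin{proof}
Take ergodic measures whose ratios tend to $h_*$ and whose lifts converge to some $\nu$. By Lemma~\ref{le.usc},
$$h(\nu)+\int(\log m-h_*\rho)\,d\nu\ge0.$$
Some ergodic component $\nu'$ of $\nu$ satisfies the same inequality, and the hypothesis forces $h(\nu')>0$. By Proposition~\ref{pr.avoid}, $\nu'$ is the lift of an invariant measure of $f$, and $\int\log m\,d\nu'=0$. So $h(\nu')\ge h_*\int\rho\,d\nu'$.
\end{proof}

\section{Horseshoes}\label{se.horse}

Let $\mu$, $S$ and $\mathcal U$ be as in Theorem~\ref{teo.A}(2), with $\mathcal U$ open. Put $h=h_\mu(f)$ and let $0<\epsilon<h/20$. We already know that $\mu$ vanishes on curves.

\subsection{Cells}
Choose a continuous $g>\log m$ with $\int g\,d\mu<\epsilon$, then $R$ as in (S), and then $r<\min(r_0,R/4)$ with $\log a(r)<\epsilon$. Enlarge $S$, keeping it compact and subanalytic of dimension at most $1$, so that the rest of the common domain of $f$ and $f^{-1}$ is the union of a finite family $\cP$ of disjoint open subanalytic sets with boundaries in $S$. We can arrange that $f$ and $f^{-1}$ are analytic local diffeomorphisms on these sets, that their diameters are less than $r/8$, and that $h_\mu(f,\cP)>h-\epsilon$. We take $\cP$ fine enough for the corresponding conditions for $f^{-1}$ to hold too, and for every measure giving nearly the same masses as $\mu$ to the elements of $\cP$ to lie in $\mathcal U$.

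Let $P(x)$ be the element of $\cP$ containing $x$. For $i\le0\le j$, the \emph{cell} $P_{i,j}(x)$ is the connected component of $x$ in the open set
$$\{y:f^ky\in P(f^kx)\text{ for }i\le k\le j\}.$$
There are countably many cells, and $f^kP_{i,j}(x)=P_{i-k,j-k}(f^kx)$ for $i\le k\le j$. Applying Proposition~\ref{pr.avoid} to the boundaries of the rational squares, we get
\begin{equation}\label{eq.shrink}
\diam P_{-n,n}(x)\to0\quad\text{for almost every }x.
\end{equation}

Let $S^*$ be the union of $S$ with the first projection of the set of points of $\Gamma^1$ which are within $r$ of a point of $K$ in each coordinate. This is a curve. By Proposition~\ref{pr.avoid}, for some $n_0$ the set
$$\{x:\ell_{S^*}(f^kx)\le n_0+|k|\text{ for all }k\in\Z\}$$
has positive measure. Take a point $q$ in the support of the restriction of $\mu$ to this set, whose orbit stays in the elements of $\cP$. Choose $\delta<r/8$ so that the maps $f^k$, $|k|\le n_0$, extend holomorphically to the closed ball $\overline B=\overline B(q,\delta)$, with images of diameter less than $r$. By the identity theorem, if $\delta$ is small, these extensions produce $\Gamma$-orbits. Let $Q\subset B(q,\delta/8)$ be a closed real square centred at $q$, and let $G_0$ be the part of the displayed set lying in $\inte Q$. Then $\mu(G_0)>0$.

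\begin{lemma}\label{le.isolate}
Let $x$ and $f^Lx$ belong to $G_0$.
\begin{enumerate}
\item A $\Gamma$-orbit $(z_k)_{0\le k\le L}$ with $|z_k-f^kx|\le r$ and $z_0,z_L\in\overline B$ does not meet $S^*$.
\item If $F_0,F_1\subset\overline B$ are closed, then $P_{0,L}(x)\cap F_0\cap f^{-L}F_1$ is compact.
\end{enumerate}
Moreover, for almost every $x\in G_0$, all the cells $P_{0,n}(x)$ meet $\partial Q$.
\end{lemma}

\begin{proof}
The orbit in (1) extends to $[-n_0,L+n_0]$, staying within $r$ of the orbit of $x$. Since $\ell_{S^*}(f^kx)\le n_0+\min(k,L-k)$, we have $z_k\notin S^*$ for $0\le k\le L$. A limit of orbit segments starting in the set in (2) therefore avoids $S$. So it is an orbit segment with the same itinerary, and it starts in the same component. This proves (2).

Suppose that $P_{0,n}(x)$ misses $\partial Q$, and so lies in $Q$. Let $L\ge n$ be a return time of $x$ to $G_0$. By (2), the nonempty set $P_{-L,0}(f^Lx)\cap Q$ is closed. It is also open in $Q$, so it equals $Q$. Hence $\mu(P_{0,L}(x))\ge\mu(Q)$ for arbitrarily large $L$. As $h_\mu(f,\cP)>0$, this happens only on a null set.
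\end{proof}

\subsection{Pushing discs forward}
Let $\mathcal D$ be the compact space of holomorphic maps $\DD\to\overline B$ which are real on $(-1,1)$.

\begin{lemma}\label{le.discs}
There is $C>0$ with the following property. Let $x,f^Lx\in G_0$ with $L\ge1$, and let $\sigma\in\mathcal D$. Let $\mathcal T$ be the set of $t\in[-\frac12,\frac12]$ such that $\sigma(t)$ has the itinerary of $x$ on $[0,L]$ and $|f^L\sigma(t)-q|\le\delta/2$. Then there are at most
$$CL^2\exp\Big(\epsilon L+3\sum_{k<L}g(f^kx,f^{k+1}x)\Big)$$
real affine maps $\alpha:\DD\to\DD$ such that the intervals $\alpha([-\frac12,\frac12])$ cover $\mathcal T$, all points of $\sigma\alpha((-1,1))$ have the itinerary of $x$ on $[0,L]$, and each $f^L\sigma\alpha$ extends to an element of $\mathcal D$.
\end{lemma}

\begin{proof}
Put $x_k=f^kx$. Take the steps given by (S), with degrees $m_k$, and let $N=m_0\cdots m_{L-1}$. The set $Z$ of Lemma~\ref{le.volume} has area at most $CLe^{\epsilon L}N$, and has at most $N$ points over each $t$. Constants below are independent of $x$, $L$ and $\sigma$.

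For $t\in\mathcal T$, let $s(t)$ be the largest $s\le1/8$ such that the germs $z_k=f^k\sigma$ at $t$ extend holomorphically to $\DD(t,s)$, with $|z_k-x_k|\le r/2$ for $0\le k\le L$ and $|z_L-q|\le\delta$. These extensions form $\Gamma$-orbits. By Lemma~\ref{le.isolate} they avoid $S^*$. So at real parameters they stay in the same elements of $\cP$, and they are orbits of $f$ by analytic continuation.

\smallskip\noindent\emph{Claim 1. If $s(t)<1/8$, then some $z_k(\DD(t,s(t)))$ has diameter at least $\delta/4$.}

At a boundary point of the disc each $z_k$ has a limit, by induction on $k$, because its cluster set is connected and finite. The limits form a $\Gamma$-orbit which avoids $S^*$. So $\Gamma$ is a holomorphic graph at each step of it, and all $z_k$ extend across the boundary point. They therefore extend to a larger disc. If all diameters were less than $\delta/4$, the inequalities defining $s(t)$ would be strict on the closed disc, contradicting maximality.

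\smallskip\noindent\emph{Claim 2. We have $\log(1/s(t))\le CLN$.}

Each coordinate of $z_{k+1}$ is a root of a monic polynomial of degree $m_k$, whose coefficients are uniformly bounded holomorphic functions of $z_k\in B(x_k,R)$. Roots depend on the coefficients with H\"older exponent $1/m_k$. So the diameters $d_k$ of the connected sets $z_k(\DD(t,s(t)))$ satisfy $d_{k+1}\le Cd_k^{1/m_k}$. As $d_0\le Cs(t)$, we get $d_k\le C^{k+1}s(t)^{1/N}$. Claim 2 now follows from Claim 1.

\smallskip\noindent\emph{Claim 3. If $s\le s(t)<2s\le1/8$, then the coordinates $z_0,\dots,z_L$ contribute at least $1/(CN)$ to the area of the part of $Z$ over $\DD(t,3s)$.}

Put $b=\delta/(144N)$, and multiply the first coordinate of $Z$ by $b/s$. By Claim 1, the graph of $(z_k)$ over $\DD(t,s(t))$ contains at least $\delta/(8b)$ points at mutual distances at least $2b$. The balls of radius $b$ about them are disjoint and lie over $\DD(t,3s)$. By Lelong's inequality, the rescaled set has area at least $\pi\delta b/8$ in their union. The first coordinate contributes at most $N\pi(3b)^2=\pi\delta b/16$ to this area. The other coordinates, which were not rescaled, contribute the rest.

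\smallskip
For each dyadic $s\le1/8$, take a maximal $s/2$-separated subset of $\{t\in\mathcal T:s\le s(t)<2s\}$. To each of its points $t$ assign the map $\alpha(u)=t+su$. These maps have the required properties. For a given $s$, the discs $\DD(t,3s)$ have bounded overlap, so Claim 3 allows at most $CLe^{\epsilon L}N^2$ maps; for $s=1/8$ this bound is trivial. By Claim 2 at most $CLN$ values of $s$ occur.
\end{proof}

\subsection{Unstable arcs}
By an \emph{arc} we mean an embedded regular open analytic arc. For $n\geq0$ put
$$\xi_n(x)=\bigcap_{i\le0}P_{i,n}(x),\qquad W^s(x)=\bigcap_{j\ge0}P_{0,j}(x).$$
The $\xi_n$ are measurable partitions. By \eqref{eq.shrink} they increase to the partition into points, and $f^L\xi_{L+n}(x)=\xi_n(f^Lx)$.

\begin{proposition}\label{pr.arcs}
For every set $Y_0$ of full measure, some atom of $\xi_0$ contains an arc which passes through uncountably many points of $Y_0\cap G_0$ with pairwise distinct forward itineraries.
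\end{proposition}

\begin{proof}
Choose $j$ and a set $G\subset G_0$ of small positive measure on which $\diam P_{-j,j}(x)<\delta/8$ and whose return time $L$ always exceeds $j$. Let $F$ be the return map, with the normalized measure, and let $\bar L=1/\mu(G)$ be the mean of $L$. Let $\cW$ be the partition of $G$ according to $L$ and the itinerary on $[0,L]$. We have $H(L)\le1+\log\bar L$, so $H(\cW)<\infty$. Abramov's formula gives $h_F:=h(F,\cW)\ge(h-\epsilon)\bar L$. The logarithm of the bound in Lemma~\ref{le.discs} has mean at most
$$c=\log C+2\log\bar L+4\epsilon\bar L.$$
The constant $C$ does not depend on $G$. So we may take $\mu(G)$ small enough that
\begin{equation}\label{eq.gap}
h_F-c>H(L).
\end{equation}

\noindent\emph{Step 1: random discs.}
For each $\sigma\in\mathcal D$ and each element of $\cW$, fix a smallest family of maps as in Lemma~\ref{le.discs}. Let $L_i$ be the $i$th return time of $x\in G$, and let $W_i$ be the element of $\cW$ containing $F^ix$. Fix a large $n$. By Lemma~\ref{le.isolate} we can choose $x'\in\partial Q\cap P_{0,L_{2n}}(x)$, depending only on this cell. For $0<i<2n$, the point $f^{L_i}x'$ lies in $P_{-j,j}(F^ix)$, hence within $\delta/4$ of $q$.

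Four affine discs in $\mathcal D$ map $[-\frac12,\frac12]$ onto the sides of $Q$. Let $\sigma_0$ be one whose side contains $x'$. Using the family attached to $(\sigma_i,W_i)$ to pass from $\sigma_i$ to $\sigma_{i+1}$, we obtain discs $\sigma_i\in\mathcal D$, $i<2n$, with $f^{L_i}x'\in\sigma_i([-\frac12,\frac12])$. They are countably valued measurable functions of $x$, and
$$H(\sigma_0)\le\log4,\qquad H(\sigma_{i+1}\mid\sigma_i,W_i)\le c.$$

Fix $l$ and $0\le i_0<l$. Let $i$ run over the $k$ indices $i_0,i_0+l,\dots$ which are less than $n$. The chain rule gives
$$kl\,h_F\le H(W_{i_0},\dots,W_{i_0+kl-1})\le H(\sigma_{i_0})+\sum_iH(W_i,\dots,W_{i+l-1}\mid\sigma_i)+klc,$$
where $H(\sigma_{i_0})$ is bounded independently of $n$. Let $\lambda_n$ be the law on $G\times\mathcal D$ of $(F^ix,\sigma_i)$, with $i$ uniform in $\{0,\dots,n-1\}$. Put $\cW^l=\bigvee_{i<l}F^{-i}\cW$. Summing over $i_0$ and using the concavity of conditional entropy, we get
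\begin{equation}\label{eq.cond}
\liminf_{n\to\infty}H_{\lambda_n}(\cW^l\mid\sigma)\ge l(h_F-c).
\end{equation}

\noindent\emph{Step 2: passing to the limit.}
For $y\in G$ with $k$th backward return time $L'$, let
$$A_k(y)=\{z\in P_{-L',0}(y)\cap\overline B:f^{-L'}z\in\overline B\}.$$
This set is compact by Lemma~\ref{le.isolate}. The connected set $\sigma_i((-1,1))$ contains $f^{L_i}x'$, and its points have a common itinerary on $[-L_i,0]$. Its preimages at the return times lie on the earlier discs. Hence it lies in $A_k(F^ix)$ for $k\le i$. Also, for $i<n$, the distance from $F^ix$ to $\sigma_i([-\frac12,\frac12])$ is at most $\diam P_{-i,i}(F^ix)$.

Give $G$ a finer Polish topology, with the same Borel sets, in which the elements of all $\cW^l$ are open and all $A_k$ are locally constant. The $\lambda_n$ have a common first marginal, so a subsequence converges weakly to some $\lambda$. By the last paragraph and \eqref{eq.shrink}, $\lambda$-almost every $(y,\sigma)$ satisfies
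$$y\in\sigma([-\tfrac12,\tfrac12])\subset\bigcap_kA_k(y)\subset\xi_0(y).$$
The number $H_\lambda(\cW^l\mid\sigma)$ is the infimum of $H_\lambda(\cW^l\mid\mathcal Q)$ over the finite partitions $\mathcal Q$ of $\mathcal D$ with null boundary. For such $\mathcal Q$ we have $H_{\lambda_n}(\cW^l\mid\mathcal Q)\to H_\lambda(\cW^l\mid\mathcal Q)$ along the subsequence, because $\cW^l$ has a fixed distribution of finite entropy. So \eqref{eq.cond} gives
\begin{equation}\label{eq.limit}
H_\lambda(\cW^l\mid\sigma)\ge l(h_F-c)\quad\text{for all }l.
\end{equation}

\noindent\emph{Step 3: the future is not atomic.}
Suppose that, for almost every $\sigma$, the conditional law of the forward $\cP$-itinerary of $y$ were purely atomic. Then, outside an event of arbitrarily small probability $\eta$, this itinerary would take at most $k(\eta)$ values for each $\sigma$. The itinerary and the return times determine all the $W_i$. Hence
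$$H_\lambda(\cW^l\mid\sigma)\le\log(2k(\eta))+lH(L)+l\,o(1).$$
The last term accounts for the exceptional event. It is uniform in $l$ as $\eta\to0$, because $H(\cW)<\infty$. This contradicts \eqref{eq.gap} and \eqref{eq.limit}.

So, for some $\sigma$, the set $\sigma([-\frac12,\frac12])$ lies in one atom of $\xi_0$ and contains uncountably many points of $Y_0\cap G$ with distinct forward itineraries. Apart from finitely many points it is a countable union of arcs, and one of these is as required.
\end{proof}

Consider the set of $x$ for which $W^s(x)$ contains an arc through $x$. It is forward invariant. It is measurable, being the projection of a Borel set of pairs formed by a point and a bounded holomorphic disc. Proposition~\ref{pr.arcs}, applied to $f^{-1}$, shows that it is not null. By ergodicity,
\begin{equation}\label{eq.stable}
\text{almost every $x$ lies on an arc }\gamma^s(x)\subset W^s(x).
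\end{equation}

\subsection{Crossings}
A \emph{box} consists of a closed rational square $Q'\subset Q$, two disjoint nonempty sets $E_1,E_2\subset Q'$ which are finite unions of closed rational squares, positive integers $j\le j'\le j''$, and a rational $\eta>0$. A \emph{crossing} is a path in $Q'$ from $E_1$ to $E_2$. Put $U_i=\{y:P_{-j'',j''}(y)\subset E_i\}$. We say that $x\in G_0$ \emph{fits} the box if:
\begin{itemize}
\item[(B1)] $P_{-j,j}(x)\subset Q$, and every crossing meets $P_{-j,n}(x)$ for all $n\ge0$;
\item[(B2)] $P_{-j',j'}(x)\subset Q'$, and $P_{-j'',0}(x)\cap\partial Q'\subset E_1\cup E_2$;
\item[(B3)] $\mu(U_i\mid\xi_{j'})(x)>\eta$ for $i=1,2$.
\end{itemize}
Conditional probabilities are taken to be constant on atoms.

\begin{lemma}\label{le.box}
For some box, the set $G_*$ of points which fit it has positive measure.
\end{lemma}

\begin{proof}
Suppose not. There are countably many boxes. So there is a set $Y_0$ of full measure whose points $y$ fit no box and satisfy \eqref{eq.shrink} and \eqref{eq.stable}. We may also require, for every box, that $\ell_{\partial Q'}(y)<\infty$, and that $\mu(U_i\mid\xi_{j'})(y)>0$ if $y\in U_i$. Proposition~\ref{pr.arcs} gives an arc $\gamma^u$ in an atom of $\xi_0$, and an uncountable set $Y\subset\gamma^u\cap Y_0\cap G_0$ such that the arcs $\gamma^s(y)$, $y\in Y$, are pairwise disjoint.

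Shortening $\gamma^u$, take analytic coordinates in which it is an interval of the horizontal axis. Suppose that $\gamma^u$ does not pass from one side of $\gamma^s(y)$ to the other at $y$. Then, over a rational interval about $y$, the arc $\gamma^s(y)$ contains the graph of a function which vanishes at $y$ and does not change sign. Two such graphs with the same interval and sign must intersect, by the intermediate value theorem. So this happens for only countably many $y\in Y$. We can therefore pick $x\in Y$ at which $\gamma^u$ changes sides, and which is accumulated by $Y$ from both directions along $\gamma^u$.

Choose $j$ with $P_{-j,j}(x)\subset Q$. Let $\gamma$ be a compact piece of $\gamma^s(x)$ about $x$ which lies in $P_{-j,0}(x)$ and is a graph over one of the original coordinate axes. Being connected, it lies in every $P_{-j,n}(x)$. Take a rational square $Q'\subset Q$ with $x$ in its interior, so small that $Q'\setminus\gamma$ is the union of the two relatively open sides $V_1,V_2$ of this graph. Choose $j'\ge j$ with $P_{-j',j'}(x)\subset Q'$. Choose $y_i\in Y\cap V_i$ such that the part of $\gamma^u$ between $y_i$ and $x$ lies in $P_{-j',j'}(x)$. By connectedness, $y_i\in\xi_{j'}(x)$.

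For $n=\ell_{\partial Q'}(x)$, the compact set $\partial Q'\cap\overline{P_{-n,0}(x)}$ misses $\gamma$. Indeed, a common point would be the centre of a $\Gamma$-orbit staying within $r_0$ of the orbit of $x$ on $[-n,n]$. So there are finite unions of rational squares $E_i\subset V_i$ which together cover this compact set, with $y_i\in\inte E_i$. Take $j''\ge\max(n,j')$ so large that $y_i\in U_i$. Then $\mu(U_i\mid\xi_{j'})(x)=\mu(U_i\mid\xi_{j'})(y_i)>0$, and every crossing meets $\gamma$. So $x$ fits this box for small $\eta$, a contradiction.
\end{proof}

Fix such a box. By the martingale theorem there are $L_*\ge j''$ and a set $G'_*\subset G_*$ of positive measure on which $\mu(G_*\mid\xi_n)>1-\eta$ for all $n\ge L_*$.

\begin{lemma}\label{le.cross}
Let $L\ge L_*$. For almost every $x\in G'_*\cap f^{-L}G_*$, the set
$$A=P_{0,L}(x)\cap Q\cap f^{-L}Q'$$
is compact, and every crossing has a subpath in $A$ whose image under $f^L$, suitably oriented, is a crossing.
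\end{lemma}

\begin{proof}
Compactness comes from Lemma~\ref{le.isolate}. By (B3) at $f^Lx$, we have $\mu(f^{-L}U_i\mid\xi_{L+j'})(x)>\eta$. So there are points $y_i\in G_*\cap\xi_{L+j'}(x)$ with $f^Ly_i\in U_i$. The cell $O=P_{-j,L+j'}(x)$ lies in $A$, by (B1) at $x$ and (B2) at $f^Lx$. It contains the cells $O_i=P_{-j,L+j''}(y_i)$, and $f^LO_i\subset E_i$. By (B1) at $y_i$, every crossing meets both $O_1$ and $O_2$.

Let $A_0$ be the component of $A$ containing $O$. Its boundary relative to $Q$ is mapped by $f^L$ into $\partial Q'\cap P_{-L,0}(f^Lx)$, and hence into $E_1\cup E_2$. As $A_0$ is closed and connected and the square $Q$ is unicoherent, each component of $Q\setminus A_0$ has connected relative boundary. This boundary is therefore mapped into just one $E_i$. Let $T_i$ be the union of $A_0\cap f^{-L}E_i$ with the components whose boundary is mapped into $E_i$. The sets $T_1$ and $T_2$ are disjoint, and they are closed because $Q$ is locally connected. They cover $Q\setminus A_0$, and $O_i\subset T_i$.

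A crossing meets both of them. So it has a subpath joining $T_1$ and $T_2$ whose interior avoids both. This subpath lies in $A_0$, and $f^L$ maps its endpoints into $E_1$ and $E_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{teo.A}(2)}
By ergodicity, $\mu(G_*'\cap f^{-L}G_*)$ is bounded away from zero along a sequence $L\to\infty$. For a large such $L$, the Shannon--McMillan--Breiman theorem and Lemma~\ref{le.cross} give $N\ge e^{(h-2\epsilon)L}$ compact sets $A^1,\dots,A^N$ with distinct itineraries on $[0,L-1]$. We may require each element of $\cP$ to occur in each of these itineraries with nearly its $\mu$-frequency.

Applying Lemma~\ref{le.cross} repeatedly to one crossing, we see that every finite sequence of these sets is followed by an orbit of $f^L$. By compactness, so is every two-sided sequence. The corresponding orbits of $f$ form a compact invariant set $\Lambda'$, contained in the union of the open elements of $\cP$. Its entropy is at least $h-2\epsilon$, and its invariant measures lie in $\mathcal U$.

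Take an ergodic measure $\mu'$ on $\Lambda'$ with entropy greater than $h-3\epsilon$. We now use Katok's theorem \cite{Ka}, in the form stated in \cite{ACW}. For a $C^2$ surface diffeomorphism and an ergodic measure $\mu'$ of positive entropy, it gives horseshoes in any neighbourhood of the support of $\mu'$, with entropy greater than $h_{\mu'}-\epsilon$ and with all invariant measures as close to $\mu'$ as we wish. Its proof involves the map only near the support of $\mu'$, and $f$ is an analytic diffeomorphism near $\Lambda'$. We obtain the required horseshoe, with $4\epsilon$ in place of $\epsilon$. \qed

\section{A return map}\label{se.return}

Let $\psi$ be an injective analytic impulsive semiflow. By analyticity, each $\varphi$-orbit meets $D\cup I(D)$ at a discrete set of times. So there is a finite union $\Delta$ of closed analytic discs, transverse to the flow and disjoint from $D\cup I(D)$, which meets $\varphi_{(0,1]}(x)$ for every $x\in\overline X$. Subdividing the discs and pushing the pieces slightly along the flow, as in \cite{BW}, we make them pairwise disjoint. Put
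$$M=(\Delta\cap X)\cup\{y\in D:\varphi_{-t}(y)\in X\text{ for all small }t>0\}.$$
Let $\iota$ be the identity on $\Delta$ and equal to $I$ on $D$. For $y\in M$, let $\rho(y)$ be the first $t>0$ with $\varphi_t(\iota y)\in D\cup\Delta$, and let $f(y)=\varphi_{\rho(y)}(\iota y)\in M$. These maps are subanalytic, and $0<\inf\rho\le\rho\le1$. Define $\Psi(y,t)=\varphi_t(\iota y)$ for $0\le t<\rho(y)$.

\begin{lemma}\label{le.return}
The maps $f$ and $\Psi$ are injective. After cutting $M$ into small pieces and placing them apart in $\R^2$ by analytic charts, $f$ is algebroid and $\rho$ extends continuously to $K$. The local degree $m(p,q)$ is at most $m(q)$ if $q\in D$, and equals $1$ if $q\in\Delta$.
\end{lemma}

\begin{proof}
A failure of injectivity gives $\iota y=\varphi_s(\iota y')$ with $0\le s<\rho(y')$, where $y\ne y'$ or $s>0$. As $\iota$ is injective, $s>0$. Then $\iota y\notin\Delta$, so $y\in D$. For small $u>0$, the points $\varphi_{-u}(y)$ and $\varphi_{s-u}(\iota y')$ of $X$ are distinct, and $\psi_u$ maps both to $I(y)$. This is excluded.

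Let $(p,q,t_0)$ be in the closure of the set of triples $(y,f(y),\rho(y))$. Let $\pi$ be the projection along orbits in an analytic flow box at $q$. Nearby triples $(y,y',t)$ satisfy
\begin{equation}\label{eq.relation}
\pi(\varphi_{t_0}(\iota y))=\pi(y'),
\end{equation}
and $t$ is a continuous function of $(y,y')$. None of the surfaces involved contains an arc of orbit. So both sides of \eqref{eq.relation} complexify to finite germs between two-dimensional spaces. Hence \eqref{eq.relation} defines an analytic set of pure dimension $2$ on which both projections have discrete fibres. Its local degree over $y$ is at most the local degree of $\pi$ on the target surface, which is the multiplicity with which the orbit meets that surface.

Cut $M$ into small subanalytic pieces on which $\rho$ has small oscillation. By compactness, one relation \eqref{eq.relation} serves for each pair of pieces. It remains to pull the pieces apart, as in Section~\ref{ss.vp}.
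\end{proof}

The map $\Psi$ conjugates the suspension of $f$ with roof $\rho$ to the restriction of $\psi$ to a set containing $\psi_1(X)$. By Abramov's formula and Theorem~\ref{teo.A},
$$h_*:=\sup\{h_\mu(\psi_1):\mu\in\mathcal M_\psi(X)\}=\sup_\mu\frac{h_\mu(f)}{\int\rho\,d\mu}<\infty,$$
where the second supremum is over the ergodic measures of $f$.

\subsection{Proof of Theorem~\ref{teo.B}}
The boundary of $D$ and the set of tangencies in $D$ have dimension at most $1$. Apply Theorem~\ref{teo.A}(2) with a set $S$ containing them and the discontinuities of $\rho$. Since $\rho$ is bounded and continuous $\mu$-almost everywhere, measures close to $\mu$ give it nearly the same integral. Hence $h_*$ is the supremum of the entropies of the horseshoes of $\psi$. The periodic orbits of a horseshoe grow at the rate of its entropy. So it remains to prove that $\htop^\tau(\psi)=h_*$.

\smallskip\noindent\emph{The lower bound.}
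On the compact suspension of a horseshoe of $f$, put
$$d(z,z')=\int_0^1\min\{1,\dist(\psi_t\Psi z,\psi_t\Psi z')\}\,dt.$$
This function is continuous, by dominated convergence. It is a metric, since $\Psi$ is injective and trajectories are continuous from the right. So it defines the topology. The number of jumps in unit time is bounded. Hence, if $\Psi z'\in B^\tau(\Psi z,T,\epsilon,\delta)$, the orbits of $z$ and $z'$ stay within $d$-distance $\epsilon+C\delta$ during $[0,T-1]$. It follows that $\htop^\tau(\psi)$ is at least the entropy of the suspension. Thus $\htop^\tau(\psi)\ge h_*$.

\smallskip\noindent\emph{The upper bound.}
Fix $\epsilon,\delta>0$. For $x\in X$, let $t_0<t_1<\cdots$ be the positive times at which its trajectory arrives at $M$, and let $p_j=f^jp_0$ be the points of arrival. Let $n$ be the first index with $t_n>T$. We use primes for the data of another point $x'$. There is $\gamma\in(0,\delta)$, independent of $T$, such that $x'\in B^\tau(x,T,\epsilon,\delta)$ whenever
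$$\dist(x,x')<\gamma,\qquad n'=n,\qquad\dist(p_j,p_j')<\gamma\ \text{ and }\ |t_j-t_j'|<\gamma\ \text{ for }j\le n.$$
Indeed, by uniform continuity of $\varphi$ and $\iota$, the trajectories can be $\epsilon$ apart at a time $t\le T$ only if $t$ lies between $t_j$ and $t_j'$ for some $j<n$ with $p_j\in D$. Such times are removed in the definition of the ball.

Given $l$, take a subanalytic partition $\cP$ of $M$ into sets of diameter less than $\gamma$, on which $\rho$ oscillates by less than $\gamma/(2l)$. Let $\rho_-$ be the function equal on each element to the infimum of $\rho$ there. To each $x$ attach:
\begin{itemize}
\item its element in a fixed finite partition of $X$ of diameter less than $\gamma$;
\item the $\cP$-itinerary of $p_0,\dots,p_n$;
\item the integers $\lfloor2t_j/\gamma\rfloor$ for the multiples $j\le n$ of $l$.
\end{itemize}
Points with the same data satisfy the conditions above. Given the itinerary, each of these integers leaves at most three choices for the next one. Hence
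$$s^\tau(T,\epsilon,\delta)\le C\,3^{T/(l\inf\rho)}N(T),$$
where $N(T)$ is the number of finite itineraries along which the sum of $\rho_-$ is at most $T+2$.

Let $h'>h_*$, and pull the elements of $\cP$ apart. By Proposition~\ref{pr.avoid}, every ergodic measure on $\hM$ satisfies $h(\nu)\le h_*\int\rho\,d\nu$. So $-h'\rho_-$ has negative pressure on $\hM$ when $l$ is large. By Section~\ref{ss.vp}, the sum of $\exp(-h'\sum\rho_-)$ over all finite itineraries converges. Therefore $N(T)\le Ce^{h'T}$. Letting $T\to\infty$, then $l\to\infty$, and then $h'\to h_*$, we obtain $\htop^\tau(\psi)\le h_*$. \qed

\subsection{Proof of Theorem~\ref{teo.C}}
Let $\nu$ be ergodic on $\hM$, and let $r>0$. A long block of a typical limit orbit $x$ is approximated by a true orbit segment $(p_k)$ with nearly the same sum of $\rho$. By Lemma~\ref{le.return}, we have $m(x_{k-1},x_k)\le m_r(p_k)$ if $p_k\in D$, and $m(x_{k-1},x_k)=1$ otherwise. The ergodic theorem and Theorem~\ref{teo.B} give
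$$\int\log m\,d\nu\le\kappa(\psi)\int\rho\,d\nu<h_*\int\rho\,d\nu.$$
By Proposition~\ref{pr.mme}, some invariant measure of $f$ satisfies $h_\mu(f)=h_*\int\rho\,d\mu$. The image of its suspension under $\Psi$ has entropy $\htop^\tau(\psi)$. \qed

\section{Examples}

\subsection{A flow with an obstacle}
Let $\varphi$ be a nonzero linear flow on the $3$-torus, and let $O$ be a small open round ball. Let $D$ be the closed hemisphere of $\partial O$ on which the velocity points into $O$ or is tangent to it. Let $I$ be any analytic embedding of a neighbourhood $\Sigma$ of $D$ in $\partial O$ into the opposite open hemisphere. The set $X=\mathbb T^3\setminus(O\cup D)$ is forward invariant. A trajectory in $X$ can reach $I(D)$ only by a jump, so trajectories do not merge. Thus $\psi$ is an injective analytic impulsive semiflow.

The flow grazes $D$ along the equator, so the first impulsive time is discontinuous and the hypotheses of \cite{ACV} fail. Theorem~\ref{teo.B} applies for every $I$. It also applies to any analytic flow without equilibria which has no arc of orbit in $\partial O$, with the incoming and outgoing parts of $\partial O$ in place of the hemispheres.

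\subsection{Proof of Theorem~\ref{teo.D}}
View the billiard map as acting on the oriented chords which join consecutive collisions. The map taking a chord to its oriented line is subanalytic with finite fibres. So the chords can be divided into finitely many small subanalytic pieces on which it is injective. We use the line as the coordinate, and pull the pieces apart.

Reflection in a straight side is an analytic diffeomorphism of the space of lines. On a curved arc, let $L^-(s,\theta)$ and $L^+(s,\theta)$ be the incoming and outgoing lines of a collision with parameter $s$ and angle $\theta$ to the tangent. A complex line meets the complexified arc in a discrete set. So $L^-$ and $L^+$ are finite holomorphic germs at every point, including tangential ones. The image of the germ $(L^-,L^+)$ is therefore analytic of pure dimension $2$, and both projections have discrete fibres on it. Hence the billiard map is algebroid in these coordinates. The change of coordinates is subanalytic, and it is an analytic diffeomorphism outside a curve. So Theorem~\ref{teo.A} gives the first assertion.

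Now suppose that the arcs are straight or focusing with nonvanishing curvature. Such a table has no cusps, so all sufficiently small chords of a focusing arc lie inside the table. Call a chord \emph{short} if it joins two nearby points of the same focusing arc, with angle $\theta$ less than a small fixed number. For short chords we use the coordinates $(s,\theta)$ of the initial point instead of the line. If the other endpoint has arclength parameter $s+u$, then $\theta$ is analytic in $(s,u)$, and $|\partial\theta/\partial u|$ at $u=0$ is half the curvature. So the passage from one short chord to the next extends to a biholomorphism near $\theta=0$. The transitions between the two kinds of coordinates are given by $L^\pm$, and the map is still algebroid.

At a nearly tangential collision with a focusing arc, at least one of the two adjacent chords is short. Away from tangency, $L^-$ is a local biholomorphism. So, if the pieces are small, a limit orbit can have $m(x_0,x_1)>1$ only if $x_0$ is a limit of chords which are not short and $x_1$ is a short chord with $\theta=0$. The approximating orbits then enter the arc near one endpoint, with angle tending to zero, and go on to make arbitrarily many short chords along it. Hence all $x_k$ with $k\ge1$ are short, and $m(x_k,x_{k+1})=1$ for $k\ge1$. By Poincar\'e recurrence, $m=1$ almost everywhere for every invariant measure on $\hM$.

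If the topological entropy is positive, Proposition~\ref{pr.mme} with $\rho=1$ gives a measure of maximal entropy. If it is zero, the Liouville measure is one. \qed

\begin{thebibliography}{CDLZ}

\bibitem[ABS]{ABS} S. M. Afonso, E. Bonotto, J. Siqueira, \emph{On the ergodic theory of impulsive semiflows}, arXiv:2206.13001.

\bibitem[ACS]{ACS} J. F. Alves, M. Carvalho, J. Siqueira, \emph{Equilibrium states for impulsive semiflows}, arXiv:1511.08437.

\bibitem[ACV]{ACV} J. F. Alves, M. Carvalho, C. H. V\'asquez, \emph{A variational principle for impulsive semiflows}, J. Differential Equations 259 (2015); arXiv:1410.2372.

\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021).

\bibitem[BR]{BR} L. Backes, F. B. Rodrigues, \emph{Topological pressure for discontinuous semiflows and a variational principle for impulsive dynamical systems}, arXiv:2003.08455.

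\bibitem[BD]{BD} V. Baladi, M. Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. 33 (2020).

\bibitem[BM]{BM} E. Bierstone, P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).

\bibitem[BW]{BW} R. Bowen, P. Walters, \emph{Expansive one-parameter flows}, J. Differential Equations 12 (1972).

\bibitem[BK]{BK} M. Brin, A. Katok, \emph{On local entropy}, in: Geometric dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[Bur]{Bur} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).

\bibitem[B97]{B97} J. Buzzi, \emph{Intrinsic ergodicity of affine maps in $[0,1]^d$}, Monatsh. Math. 124 (1997).

\bibitem[B09]{B09} J. Buzzi, \emph{Maximal entropy measures for piecewise affine surface homeomorphisms}, Ergodic Theory Dynam. Systems 29 (2009).

\bibitem[Ca]{Ca} J. Carrand, \emph{A direct proof of the existence of MME for finite horizon Sinai billiards}, arXiv:2403.13626.

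\bibitem[CD]{CD} V. Climenhaga, J. Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.

\bibitem[CDLZ]{CDLZ} V. Climenhaga, M. Demers, Y. Lima, H.-K. Zhang, \emph{Lyapunov exponents and nonadapted measures for dispersing billiards}, Comm. Math. Phys. 405 (2024).

\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Institut Fourier, Grenoble, 2012.

\bibitem[DV]{DV} H. De Th\'elin, G. Vigny, \emph{Entropy of meromorphic maps and dynamics of birational maps}, arXiv:0806.4284.

\bibitem[Gr]{Gr} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003).

\bibitem[JS]{JS} N. Jaque, B. San Mart\'in, \emph{Topological entropy and metric entropy for regular impulsive semiflows}, arXiv:1909.09897.

\bibitem[Ka]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

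\bibitem[KS]{KS} A. Katok, J.-M. Strelcyn, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. 1222, Springer, 1986.

\bibitem[KY]{KY} J. Kennedy, J. A. Yorke, \emph{Topological horseshoes}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[KR]{KR} B. Kruglikov, M. Rypdal, \emph{A piece-wise affine contracting map with positive entropy}, Discrete Contin. Dyn. Syst. 16 (2006).

\bibitem[LM]{LM} Y. Lima, C. Matheus, \emph{Symbolic dynamics for non-uniformly hyperbolic surface maps with discontinuities}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[Ne]{Ne} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989).

\bibitem[Sh]{Sh} P. Shields, \emph{The ergodic theory of discrete sample paths}, Amer. Math. Soc., 1996.

\bibitem[TP]{TP} N. Tamblay, J. F. Pe\~na, \emph{Natural expansiveness and equilibrium states for semiflows}, arXiv:2611.06565.

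\bibitem[Yo]{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
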